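\documentclass{amsart}
\usepackage{amsmath,amssymb}

\newtheorem{dfn}{Definition}[section]
\newtheorem{thm}[dfn]{Theorem}
\newtheorem{prop}[dfn]{Proposition}
\newtheorem{lem}[dfn]{Lemma}
\newtheorem{remark}[dfn]{Remark}
\newtheorem{example}[dfn]{Example}
\numberwithin{equation}{section}

\newcommand{\T}{\mathbb{T}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cF}{\mathcal{F}}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\curl}{curl}
\DeclareMathOperator{\supp}{supp}

\title[Unique continuation uniformly in the viscosity]{Unique continuation for the Euler and Navier--Stokes equations uniformly in the viscosity}
\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{document}
\begin{abstract}
We prove H\"older stability for the continuation of an incompressible flow from an open set along particle paths, with constant and exponent independent of the viscosity $\nu\in[0,1]$. Away from these paths, the linearized problem has no uniform modulus of continuity. For $\nu=0$ we obtain unique continuation for Lipschitz solutions of the Euler equations. If every particle visits the open set, we also obtain Lipschitz stability for these equations and exact controllability of their linearization on the torus. The proof uses a Carleman estimate that is uniform in $\nu$, with weight functions built from the length of integral curves of the material derivative.
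\end{abstract}
\maketitle

\section{Introduction}
Let $d\ge2$ and $T>0$, let $\Omega$ be an open subset of a flat torus $\T^d$, let $\omega\subset\Omega$ be open and nonempty, and put $Q:=\Omega\times(0,T)$. Thus $\Omega$ may be the whole torus, or a bounded domain of $\R^d$ placed in a large torus. For $0\le\nu\le1$ and a divergence-free Lipschitz vector field $A$, we set
\[P_\nu w:=\partial_tw+A(x,t)\cdot\nabla w-\nu\Delta w\]
and consider, without boundary conditions, the system
\begin{equation}\label{oseen}P_\nu v+B(x,t)v+\nabla p=f,\qquad\dv v=0\quad\text{in }Q,\end{equation}
where $B$ is a bounded matrix. Such a system is satisfied by the difference of two solutions of the Navier--Stokes equations
\begin{equation}\label{NS}\partial_tu+u\cdot\nabla u-\nu\Delta u+\nabla p=f_0,\qquad\dv u=0\quad\text{in }Q,\end{equation}
which are the Euler equations when $\nu=0$. We ask where $v$ is determined by its values in $\omega\times(0,T)$ with a stability that does not deteriorate as $\nu\to0$.

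\subsubsection*{State of the art}
For fixed $\nu>0$, unique continuation for the Stokes system with lower-order terms goes back to Fabre and Lebeau \cite{FL}. Quantitative forms were proved by Lin, Uhlmann, and Wang \cite{LUW}, Badra, Caubet, and Dard\'e \cite{BCD}, and Bellassoued, Imanuvilov, and Yamamoto \cite{BIY}; for global observability see \cite{FGIP}. These results use the viscous term as the principal part, and their constants depend on $\nu$. The numerical analysis of data assimilation built on such estimates by Boulakia, Burman, Fern\'andez, and Voisembert \cite{BBFV} concerns low Reynolds numbers.

More is known for the scalar equation $P_\nu w=0$. In the stationary case, Burman, Nechita, and Oksanen \cite{BNO1} proved a H\"older estimate whose constant grows exponentially in a power of the P\'eclet number. In \cite{BNO2} they obtained finite element error bounds along characteristics in the convection-dominated regime. Under boundary conditions, Coron and Guerrero \cite{CG} and Guerrero and Lebeau \cite{GL} proved uniform observability in large time when the characteristics meet the observation set. Laurent and L\'eautaud \cite{LL} showed that the time needed can be much longer than the travel time. For the Stokes system, B\'arcena-Petisco \cite{BP} studied a constant drift in a square and in a cube.

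For the Euler equations, the controllability theorems of Coron \cite{Coron} and Glass \cite{Glass} are based on potential flows, around which the linearized vorticity equation does not involve the velocity. Around a rotational flow it does, and the coupling is nonlocal. We know of no unique continuation theorem for general time-dependent rotational Euler flows, and of no quantitative one for \eqref{oseen} with variable coefficients that is uniform in $\nu$.

\subsubsection*{Purpose of this paper}
We prove both, under a geometric condition of the kind introduced for waves in \cite{BLR}. Only the velocity is observed, in $L^2$, and the flow need not be small, stationary, or irrotational.

The starting point is an idea of Floridia and Takase \cite{FT}. For first-order hyperbolic equations, they took the length of integral curves as a Carleman weight, so that the finiteness of this length replaces any convexity assumption. We use the length, measured in time, of the integral curve of $\partial_t+A\cdot\nabla$ joining a point to $\omega$. This function varies at unit rate along the flow. After a maximization over the departure time it also has no spatial critical point outside $\omega$ (Lemma \ref{weight}). Hence it serves both the transport of the vorticity and the elliptic system that recovers the velocity. Common weights for a parabolic and a transport equation were used, with fixed viscosity and other constructions, in \cite{CRZ}, \cite{BEG}, and \cite{EGG}.

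The second point is that such a weight gives a Carleman estimate for $P_\nu$ that is uniform in $\nu\in[0,1]$, both upstream and downstream (Proposition \ref{Carleman}). It gains half a power of the large parameter. The elliptic step loses exactly half a power, and a second large parameter closes the argument.

\subsubsection*{Structure of this paper}
Section \ref{Preliminary} contains the definitions and the results: uniform H\"older stability (Theorem \ref{local}), its sharpness (Theorem \ref{sharp}), global stability (Theorem \ref{global}), and applications to \eqref{NS} and to control (Theorems \ref{nonlinear} and \ref{control}). In section \ref{Tools} we prove the Carleman estimates, construct the weights, and state the energy estimates. The theorems are proved in section \ref{Proofs}, and the energy estimates in the Appendix.

\section{Preliminary and statements of main results}\label{Preliminary}
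We fix a Lipschitz vector field $\bar A$ on $\T^d\times[0,T]$, the reference flow. Let $X_{r,t}(z)$ be the position at time $t$ of the particle of $\bar A$ that is at $z$ at time $r$. We write
\[\Gamma:=\partial\Omega\cap\overline{\Omega\setminus\omega}\]
for the unobserved part of the boundary.

\begin{dfn}\label{visible}
A point $(x_0,t_0)\in Q$ is called visible if there is $(z,r_0)\in\omega\times(0,T)$ such that $X_{r_0,t_0}(z)=x_0$ and
\begin{equation}\label{streak}X_{r,t}(z)\notin\Gamma\quad\text{for all $r$ between $r_0$ and $t_0$ and all $t$ between $r$ and $t_0$}.\end{equation}
It is called hidden if there is an interval $[t_-,t_+]\subset[0,T]$ containing $t_0$ on which $X_{t_0,t}(x_0)\notin\overline\omega$, and each endpoint $t_\pm$ either belongs to $\{0,T\}$ or satisfies $X_{t_0,t_\pm}(x_0)\notin\overline\Omega$.
\end{dfn}

\begin{remark}\label{cases}
Condition \eqref{streak} is automatic if $\Gamma=\emptyset$, and also if $\Omega$ is invariant under the flow, as with impermeable walls. If $\bar A$ is stationary, it holds whenever the path from $z$ to $x_0$ stays in $\Omega$. In these three cases every point is visible or hidden, unless its path touches $\partial\omega$ or $\partial\Omega$ without crossing it. For unsteady flows through an unobserved boundary, there may be other points that are neither, and we make no claim about them.
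\end{remark}

\begin{example}
The Poiseuille flow $(1-x_2^2,0)$ in $\Omega=(0,1)\times(-1,1)$ is rotational and solves \eqref{NS} with $f_0=0$ for every $\nu$. A point $(x,T/2)$ is visible for large $T$ if the horizontal line through $x$ meets $\omega$. It is hidden if that line misses $\overline\omega$.
\end{example}

For $M,\varepsilon>0$, let $\cC(M,\varepsilon)$ be the set of triples $(\nu,A,B)$ with $\nu\in[0,1]$, $\dv A=0$ in $Q$, and
\[\|A\|_{W^{1,\infty}(Q)}+\|B\|_{L^\infty(Q)}\le M,\qquad\|A-\bar A\|_{L^\infty(Q)}\le\varepsilon.\]
In particular, $A$ and $B$ may depend on $\nu$. Given $f\in L^2(Q)$, a solution is a field $v\in L^2(Q)$, with $\nabla v\in L^2_{\rm loc}(Q)$ if $\nu>0$, that satisfies \eqref{oseen} for some distribution $p$. We set
\[\cD:=\|v\|_{L^2(\omega\times(0,T))}+\|f\|_{L^2(Q)},\qquad\cM:=\|v\|_{L^2(Q)}+\|f\|_{L^2(Q)}.\]

\subsection{Local stability}
\begin{thm}\label{local}
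Let $M>0$, and let $K\subset Q$ be a compact set of visible points. Then there exist an open set $G$ with $K\subset G\subset Q$ and constants $\varepsilon>0$, $C>0$, $\alpha\in(0,1)$ such that
\begin{equation}\label{holder}\|v\|_{L^2(G)}\le C\,\cD^\alpha\cM^{1-\alpha}\end{equation}
for all $(\nu,A,B)\in\cC(M,\varepsilon)$ and all solutions of \eqref{oseen}.
\end{thm}

In general one cannot take $\alpha=1$. Indeed, if $A$ is constant and $B=f=0$, the gradient of any harmonic function is a solution for every $\nu$. The next theorem shows that the geometric condition cannot be dropped.

\begin{thm}\label{sharp}
Let $A=\bar A$ and $B$ be smooth on $\T^d\times[0,T]$, with $\dv A=0$. Let $G\subset Q$ be an open set containing a hidden point. Then there exists $C>0$ such that, for every large $k$ and every $\nu\in[0,k^{-3}]$, system \eqref{oseen} with $f=0$ has a solution satisfying
\[\cM\le C,\qquad\cD\le C/k,\qquad\|v\|_{L^2(G)}\ge1/C.\]
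\end{thm}

\subsection{Global stability}
We now assume that
\begin{equation}\label{GCC}
\begin{gathered}\Omega\setminus\omega\ \text{is compact, and for every }x\in\Omega\setminus\omega\\
\text{there is }t\in(0,T)\text{ with }X_{0,t}(x)\in\omega.\end{gathered}
\end{equation}
Compactness holds for any $\omega$ if $\Omega=\T^d$, and for a bounded domain if $\omega$ contains a collar of the boundary.

On $\T^d$ we abbreviate the $L^2(\T^d)$ norm to $|\cdot|_2$. The Cauchy problem for \eqref{oseen} on $\T^d$ is well posed in divergence-free $L^2$ fields, and the energy identity holds. This includes $\nu=0$, because then $\Delta p=\dv(f-Bv-v\cdot\nabla A)$, so that $\nabla p$ is a bounded perturbation of a transport equation.

\begin{thm}\label{global}
Assume \eqref{GCC} and let $M>0$. There exist $\varepsilon>0$, $C>0$, and $\alpha\in(0,1)$ such that the following holds for all $(\nu,A,B)\in\cC(M,\varepsilon)$ and all solutions of \eqref{oseen}.

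{\rm(i)} If $\nu=0$, then $\|v\|_{L^2(Q)}\le C\cD$.

{\rm(ii)} If $\Omega=\T^d$ and $f=0$, then
\begin{equation}\label{final}|v(T)|_2\le C\,\cD^\alpha|v(0)|_2^{1-\alpha}.\end{equation}
If moreover $v(0)\ne0$ and $|\nabla v(0)|_2\le E<\infty$, then
\begin{equation}\label{initial}|v(0)|_2\le C\exp\Big(\frac{C\nu E^2}{|v(0)|_2^2}\Big)\cD,\qquad
|v(0)|_2\le C\cD+\frac{C\sqrt\nu\,E}{\sqrt{\log(2+\sqrt\nu E/\cD)}}.\end{equation}
\end{thm}

Thus initial states of frequency at most $\nu^{-1/2}$ are recovered with uniform Lipschitz stability. By Theorem \ref{sharp}, statement (i) fails on $\T^d$ for smooth coefficients as soon as one particle avoids $\overline\omega$ during $[0,T]$.

\subsection{Applications}
\begin{thm}\label{nonlinear}
Let $M>0$, and let $K\subset Q$ be a compact set of visible points. There exist an open set $G\supset K$ and $\varepsilon>0$, $C>0$, $\alpha\in(0,1)$ with the following property. If $u_1,u_2$ solve \eqref{NS} with the same $\nu\in[0,1]$ and the same $f_0$, and
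\[\|u_1\|_{W^{1,\infty}(Q)}+\|u_2\|_{L^\infty(0,T;W^{1,\infty}(\Omega))}\le M,\qquad\|u_1-\bar A\|_{L^\infty(Q)}\le\varepsilon,\]
then
\[\|u_1-u_2\|_{L^2(G)}\le C\|u_1-u_2\|_{L^2(\omega\times(0,T))}^\alpha.\]
If $\nu=0$ and \eqref{GCC} holds, this estimate is valid with $G=Q$ and $\alpha=1$.
\end{thm}

Taking for $\bar A$ an extension of $u_1$, we see that two Lipschitz Euler flows that agree in $\omega\times(0,T)$ agree near every point that is visible for one of them.

\begin{thm}\label{control}
Let $\Omega=\T^d$, assume \eqref{GCC}, and let $M>0$. There exist $\varepsilon,C,\beta>0$ with the following property. For all $(\nu,A,B)\in\cC(M,\varepsilon)$, $\eta\in(0,1)$, and divergence-free $v_0\in L^2(\T^d)$, there is $f\in L^2(Q)$ vanishing outside $\omega\times(0,T)$ such that the solution of \eqref{oseen} with $v(0)=v_0$ satisfies
\[|v(T)|_2\le\eta|v_0|_2,\qquad\|f\|_{L^2(Q)}\le C\eta^{-\beta}|v_0|_2.\]
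If $\nu=0$, one can achieve $v(T)=0$ with $\|f\|_{L^2(Q)}\le C|v_0|_2$.
\end{thm}

We do not prove exact controllability with uniform cost for $\nu>0$.

\section{Carleman estimates and energy estimates}\label{Tools}
The operators $\nabla$, $\Delta$, $\dv$, and $\curl$ act on $x$ only, and $(\curl v)_{ij}:=\partial_iv_j-\partial_jv_i$. We denote by $\|\cdot\|$ and $(\cdot,\cdot)$ the space-time $L^2$ norm and inner product.

\subsection{Carleman estimates}
\subsubsection{General statements}
Let $U\subset\R^{d+1}$ be bounded and open, $\psi\in C^\infty(\overline U)$, and $\|A\|_{W^{1,\infty}(U)}\le M$. We assume that, for some $\delta>0$,
\begin{equation}\label{nondeg}|\nabla\psi|\ge\delta,\qquad|\partial_t\psi+A\cdot\nabla\psi|\ge\delta\quad\text{in }U,\end{equation}
and we set $\varphi:=se^{\lambda\psi}$ and $\tau:=\lambda\varphi$. The constants $C$, $\lambda_0\ge1$, and those implied by $O(\cdot)$ depend only on $d$, $M$, $\delta$, and a bound for $\|\psi\|_{C^2}$. Hence they are unchanged when $U$ shrinks. Constants $C'$ may also depend on $\lambda$, $\psi$, $U$, and the chosen compact sets and cutoff functions. No constant depends on $s$ or $\nu$.

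\begin{prop}\label{Carleman}
Assume \eqref{nondeg}. There exist $\lambda_0$ and $C$ such that, if $\lambda\ge\lambda_0$, $\tau\ge\lambda^2$ in $U$, and $\nu\in[0,1]$, then
\begin{equation}\label{C1}\lambda\int_U\tau(1+\nu\tau)^2e^{2\varphi}|w|^2\le C\int_Ue^{2\varphi}|P_\nu w|^2\end{equation}
for all $w\in L^2$ with compact support in $U$ and $P_\nu w\in L^2$. Moreover,
\begin{equation}\label{C2}\lambda\int_U\tau^3e^{2\varphi}|w|^2\le C\int_Ue^{2\varphi}|\Delta w|^2,\qquad w\in C_c^\infty(U).\end{equation}
\end{prop}

\begin{proof}
By Friedrichs' lemma we may assume that $w$ is smooth. Put $z:=e^\varphi w$ and
\begin{gather*}a:=\partial_t\psi+A\cdot\nabla\psi,\qquad y:=\nu\tau|\nabla\psi|^2,\qquad\kappa:=1+\nu\tau,\\
b:=A+2\nu\tau\nabla\psi,\qquad Y:=\partial_t+b\cdot\nabla,\qquad V:=\tau(a+y).\end{gather*}
We split the conjugated operator in the manner of \cite{FI}, with
\[L_1z:=-\nu\Delta z-Vz,\qquad L_2z:=Yz+2\lambda yz.\]
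A direct calculation gives
\[L_1z+L_2z=e^\varphi P_\nu w+(\lambda y-\nu\tau\Delta\psi)z.\]
Since $\lambda^2\le\tau$, the square of the last term is $O(\tau\kappa^2z^2)$. We also have $Y\tau=\lambda\tau(a+2y)$, and hence
\begin{gather*}YV=\lambda\tau(a+2y)^2+O(\tau\kappa^2),\qquad\nabla y=O(\lambda\nu\tau),\\
\partial_ib_j=2\lambda\nu\tau\,\partial_i\psi\,\partial_j\psi+O(\kappa),\qquad\dv b=2\lambda y+O(\kappa).\end{gather*}
Integration by parts yields
\begin{align*}2(-Vz,L_2z)&=\int(YV+V\dv b-4\lambda yV)z^2\\
&=\int\big[\lambda\tau(a^2+2ay+2y^2)+O(\tau\kappa^2)\big]z^2\end{align*}
and
\begin{align*}2(-\nu\Delta z,L_2z)&=\nu\int\Big[2\sum_{i,j}\partial_ib_j\,\partial_iz\,\partial_jz+(4\lambda y-\dv b)|\nabla z|^2+4\lambda z\nabla y\cdot\nabla z\Big]\\
&\ge-C\int\big(\nu\kappa|\nabla z|^2+\tau\kappa^2z^2\big).\end{align*}
In the last line we dropped the nonnegative terms $4\lambda\nu^2\tau(\nabla\psi\cdot\nabla z)^2$ and $2\lambda\nu y|\nabla z|^2$, and we used $\lambda^2\nu^2\tau|z||\nabla z|\le\nu\kappa|\nabla z|^2+\tau\kappa^2z^2$.

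The uniformity in $\nu$ comes from the inequality
\[a^2+2ay+2y^2\ge\tfrac13(a^2+y^2)\ge\kappa^2/C,\]
which holds by \eqref{nondeg} whatever the sign of $a$. It gives
\[\|L_1z\|^2+\frac\lambda C\int\tau\kappa^2z^2\le2\|e^\varphi P_\nu w\|^2+C\int\big(\nu\kappa|\nabla z|^2+\tau\kappa^2z^2\big).\]
Finally, we integrate by parts in $(L_1z,\kappa z)$ and use $\nabla\kappa=O(\lambda\nu\tau)$ and $V=O(\tau\kappa)$ to get
\[\int\nu\kappa|\nabla z|^2\le2\|L_1z\|\|\kappa z\|+C\int\tau\kappa^2z^2\le\lambda^{-2}\|L_1z\|^2+C\int\tau\kappa^2z^2.\]
This proves \eqref{C1} for large $\lambda$. For the classical estimate \eqref{C2}, repeat the calculation with $\nu=1$ and with $\partial_t+A\cdot\nabla$ deleted. Then $a=0$, and $2y^2\ge\kappa^2/C$ still holds.
\end{proof}

The vorticity of an $L^2$ field lies in $H^{-1}$, so we shift these estimates by one derivative. Such shifts are a standard device; see \cite{KSU} and \cite{EGG}. Put
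\[\sigma:=s\lambda,\qquad J:=(\sigma^2-\Delta)^{-1},\qquad\|z\|_-:=\|J^{1/2}z\|.\]
The norm $\|\cdot\|_-$ is dual to $(\sigma^2\|g\|^2+\|\nabla g\|^2)^{1/2}$. If $\lambda|\psi|\le1$ in $U$, then $\sigma/3\le\tau\le3\sigma$. In that case, for $\sigma\ge1$ and $H\in L^2$ with compact support in $U$,
\begin{equation}\label{neg}\|e^\varphi H\|_-\le\sigma^{-1}\|e^\varphi H\|,\qquad\|e^\varphi\partial_iH\|_-\le C\|e^\varphi H\|.\end{equation}
If $b$, $\dv b$, and $c$ are Lipschitz in $x$, we interpret $b\cdot\nabla z$ as $\dv(bz)-(\dv b)z$ for $z\in H^{-1}$. For $g\in H^1$ we then have
\begin{equation}\label{comm}
\begin{split}[\Delta,b\cdot\nabla+c]g&=\sum_{i,k}\partial_i\big((\partial_ib_k+\partial_kb_i)\partial_kg\big)-\nabla\dv b\cdot\nabla g\\
&\quad+\dv(g\nabla c)+\nabla c\cdot\nabla g.\end{split}
\end{equation}

\begin{prop}\label{shift}
Assume \eqref{nondeg}, $\dv A=0$, $\lambda\ge\lambda_0$, and $\lambda|\psi|\le1$ in $U$. Let $K\subset U$ be compact. Then, for all $s\ge C'$ and $\nu\in[0,1]$,
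\begin{align}
\lambda\sigma\|e^\varphi w\|_-^2&\le C\|e^\varphi P_\nu w\|_-^2,\label{S1}\\
\lambda\|e^\varphi u\|^2&\le C\sigma\big(\|e^\varphi\curl u\|_-^2+\|e^\varphi\dv u\|_-^2\big).\label{S2}
\end{align}
Here $w$ and the vector field $u$ are supported in $K$, with $w,P_\nu w\in L^2(\R;H^{-1}(\R^d))$ and $u\in L^2$.
\end{prop}

\begin{proof}
Take $\zeta\in C_c^\infty(U)$ equal to $1$ near $K$, and put $\kappa_0:=1+\nu\sigma$. We have
\[e^\varphi P_\nu e^{-\varphi}=\partial_t-\nu\Delta+b\cdot\nabla+c,\]
where $b=A+2\nu\nabla\varphi$ and $c=-\partial_t\varphi-A\cdot\nabla\varphi+\nu\Delta\varphi-\nu|\nabla\varphi|^2$. We multiply $b$ and $c$ by a function in $C_c^\infty(U)$ that equals $1$ near $\supp\zeta$, and call the resulting operator on $\R^{d+1}$ $L$. Since $\dv A=0$, its coefficients satisfy
\[|b|+|\nabla b|+|\nabla\dv b|\le C'\kappa_0,\qquad|\nabla c|\le C'\sigma\kappa_0.\]

Let $z:=e^\varphi w$, $g:=Jz$, $g_0:=\sigma g$, and $g_j:=\partial_jg$ for $1\le j\le d$. Then $\sum_j\|g_j\|^2=\|z\|_-^2$. By \eqref{comm},
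\[(\sigma^2-\Delta)Lg=Lz-[\Delta,L]g,\qquad\|[\Delta,L]g\|_-\le C'\kappa_0\|z\|_-.\]
Together with $L\partial_jg=\partial_jLg-\partial_jb\cdot\nabla g-(\partial_jc)g$, this gives
\[\sum_{j=0}^d\|Lg_j\|^2\le C\|Lz\|_-^2+C'\kappa_0^2\|z\|_-^2.\]
At a fixed distance from the origin, the kernel of $J$ and its derivatives are exponentially small in $\sigma$. Since $z$ is supported in $K$, it follows that
\[\|(1-\zeta)g_j\|+\|[L,\zeta]g_j\|\le C'\sigma^{-1}\|z\|_-.\]
Applying \eqref{C1} to $e^{-\varphi}\zeta g_j$ and summing over $j$, we obtain for large $s$
\[\lambda\sigma\kappa_0^2\|z\|_-^2\le C\|Lz\|_-^2+C'\kappa_0^2\|z\|_-^2.\]
The last term is absorbed, and \eqref{S1} follows.

We prove \eqref{S2} by duality. By \eqref{C2} and the Hahn--Banach theorem, there is a vector field $h$ on $U$ with
\[\Delta h=e^{2\varphi}u,\qquad\|e^{-\varphi}h\|\le C(\lambda\sigma^3)^{-1/2}\|e^\varphi u\|.\]
On a spatial ball of radius $1/\sigma$, the oscillation of $\varphi$ is $O(1)$. We sum the interior $H^2$ estimates over a covering by such balls with bounded overlap, and integrate in $t$. For large $s$ this gives
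\begin{align*}\sigma\|\zeta e^{-\varphi}\nabla h\|+\|\nabla(\zeta e^{-\varphi}\nabla h)\|&\le C\big(\sigma^2\|e^{-\varphi}h\|+\|e^\varphi u\|\big)\\
&\le C(\sigma/\lambda)^{1/2}\|e^\varphi u\|.\end{align*}
Now $\Delta u_j=\sum_i\partial_i\Theta_{ij}$, where $\Theta_{ij}:=(\curl u)_{ij}+\delta_{ij}\dv u$. Therefore
\[\|e^\varphi u\|^2=(u,\Delta h)=-\sum_{i,j}\langle e^\varphi\Theta_{ij},\zeta e^{-\varphi}\partial_ih_j\rangle\le C(\sigma/\lambda)^{1/2}\|e^\varphi\Theta\|_-\|e^\varphi u\|.\qedhere\]
\end{proof}

\subsubsection{Realization of weight functions}
The following lemma will be applied to the set of points where \eqref{holder} fails. Arguing by contact with a closed set is classical; see \cite[Section 8.5]{Hormander}.

\begin{lem}\label{weight}
Let $\cF$ be a relatively closed subset of $Q$ that is disjoint from $\omega\times(0,T)$ and contains a visible point. Then there are $(x_*,t_*)\in\cF$ and a $C^2$ function $\Psi$ near $(x_*,t_*)$ such that $\Psi|_\cF$ has a local maximum at $(x_*,t_*)$ and, at this point,
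\[\nabla\Psi\ne0,\qquad\partial_t\Psi+\bar A\cdot\nabla\Psi\ne0.\]
\end{lem}

\begin{proof}
Let $(x_0,t_0)\in\cF$ be visible, and let $(z,r_0)$ be as in Definition \ref{visible}. Since $x_0\notin\omega$, we have $r_0\ne t_0$. The statement is invariant under time reversal, so we may assume $r_0<t_0$. By the definition of $\Gamma$, the set $\cF$ is closed in the open set $\widetilde Q:=(\T^d\setminus\Gamma)\times(0,T)$.

Fix $\varrho\in C^\infty(\T^d)$ that equals $|x-z|^2$ near $z$ and is positive away from $z$. For $\Lambda>0$ set
\begin{align*}S&:=\{(x,t,r)\mid x\in\T^d,\ r_0\le r\le t\le T\},\\
S_\Lambda&:=\{(x,t,r)\in S\mid\varrho(X_{t,r}(x))+(t-t_0)_+^3\le2T/\Lambda\}.\end{align*}
As $\Lambda\to\infty$, the compact sets $S_\Lambda$ decrease to the set where $t\le t_0$ and $x=X_{r,t}(z)$. By \eqref{streak} we can therefore fix $\Lambda$ so that $(x,t)\in\widetilde Q$ on $S_\Lambda$. We also take $\Lambda$ so large that $\{\varrho\le2T/\Lambda\}$ lies in $\omega$ and contains no critical point of $\varrho$ other than $z$.

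Let $A'$ be a smooth mollification of $\bar A$, with flow $X'$, and define
\begin{equation}\label{Psi}\Psi(x,t,r):=-(t-r)-\Lambda\varrho(X'_{t,r}(x))-\Lambda(t-t_0)_+^3.\end{equation}
Here $t-r$ is the length in time of the integral curve, and the second term forces that curve to start near $z$. The Lipschitz constant of $A'$ is bounded independently of the mollification, and hence so is $\nabla\Psi$. We can thus choose $A'$ so close to $\bar A$ that
\[\Lambda|\varrho\circ X'_{t,r}-\varrho\circ X_{t,r}|\le T/2,\qquad|(\bar A-A')\cdot\nabla\Psi|\le1/2\quad\text{on }S.\]
Then $\Psi<-3T/2$ on $S\setminus S_\Lambda$, whereas $\Psi(x_0,t_0,r_0)>-3T/2$. The part of $S_\Lambda$ where $(x,t)\in\cF$ is compact. Hence $\Psi$ attains its maximum over $\{(x,t,r)\in S\mid(x,t)\in\cF\}$ at some point $(x_*,t_*,r_*)$, and there
\[\varrho(X'_{t_*,r_*}(x_*))\le3T/(2\Lambda).\]

If $r_*=t_*$, this inequality gives $x_*\in\omega$, which is impossible. So $r_*<t_*$, and the restriction of $\Psi(\cdot,\cdot,r_*)$ to $\cF$ has a local maximum at $(x_*,t_*)$. Since $X'_{t,r}(x)$ is constant along the flow of $A'$,
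\[\partial_t\Psi+\bar A\cdot\nabla\Psi=-1-3\Lambda(t-t_0)_+^2+(\bar A-A')\cdot\nabla\Psi\le-1/2.\]
Finally, suppose that $\nabla\Psi(x_*,t_*,r_*)=0$. As $X'_{t_*,r_*}$ is a diffeomorphism, $\nabla\varrho$ vanishes at $X'_{t_*,r_*}(x_*)$. Then $\partial_r\Psi(x_*,t_*,r_*)=1$. Since $r_*<t_*$, we could increase $\Psi$ by increasing $r$, a contradiction. Thus $\Psi(\cdot,\cdot,r_*)$ has all the required properties.
\end{proof}

\subsection{Energy estimates}
Let $(\nu,A,B)\in\cC(M,\varepsilon)$, let $v$ solve \eqref{oseen}, and put $W:=\curl v$. Since $\dv A=0$,
\[P_\nu W_{ij}=\partial_i(f-Bv)_j-\partial_j(f-Bv)_i-\sum_k\partial_k(v_j\,\partial_iA_k-v_i\,\partial_jA_k).\]
Thus $P_\nu W=\sum_k\partial_kH_k$ with $|H_k|\le C(|v|+|f|)$, where $C$ depends only on $d$ and $M$. For a smooth cutoff function $\chi$ it follows that
\begin{equation}\label{vort}P_\nu(\chi W)=\sum_k\big[\partial_k(\chi H_k)-H_k\partial_k\chi-2\nu\,\partial_k(W\partial_k\chi)\big]+mW,\end{equation}
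where $m:=\partial_t\chi+A\cdot\nabla\chi+\nu\Delta\chi$ is Lipschitz. We always read the last term as
\begin{equation}\label{mW}mW_{ij}=\partial_i(mv_j)-\partial_j(mv_i)-v_j\partial_im+v_i\partial_jm.\end{equation}
The constants in the next two lemmas are independent of $(\nu,A,B)\in\cC(M,\varepsilon)$ and of the solution.

\begin{lem}\label{energy}
{\rm(i)} If $K\subset G\subset Q$, with $K$ compact and $G$ open, then
\[\nu\|W\|_{L^2(K)}^2\le C\big(\|v\|_{L^2(G)}^2+\|f\|_{L^2(G)}^2\big).\]

{\rm(ii)} If $\nu=0$ and $\chi\in C_c^\infty(\Omega)$, then $e(t):=\|\chi W(t)\|_{H^{-1}(\T^d)}^2$ is absolutely continuous and
\[|e'(t)|\le C\big(\|v(t)\|_{L^2(\Omega)}^2+\|f(t)\|_{L^2(\Omega)}^2\big).\]
\end{lem}

\begin{lem}\label{energy2}
Let $\Omega=\T^d$ and $f=0$. Then $|v(t')|_2\le C|v(t)|_2$ for $t\le t'$. If $0\ne v(0)\in H^1(\T^d)$ and $N_0:=\nu|\nabla v(0)|_2^2/|v(0)|_2^2$, then
\[|v(0)|_2\le Ce^{CN_0}|v(t)|_2,\qquad0\le t\le T.\]
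For $\nu=0$ this holds with $N_0=0$ for all $v(0)\in L^2(\T^d)$.
\end{lem}

\section{Proofs of main results}\label{Proofs}
\subsection{Proof of Theorem \ref{local}}
Fix $M$. We call a point of $Q$ stable if it has an open neighborhood $G$ on which \eqref{holder} holds, for some $\varepsilon$, $C$, and $\alpha$, for all $(\nu,A,B)\in\cC(M,\varepsilon)$ and all solutions. The stable points form an open set containing $\omega\times(0,T)$. Since $\cD\le\cM$, the exponent in \eqref{holder} can always be lowered. Hence every compact set of stable points has a neighborhood on which \eqref{holder} holds.

Let $\cF$ be the set of points of $Q$ that are not stable, and suppose that it contains a visible point. Take $\theta_*:=(x_*,t_*)\in\cF$ and $\Psi$ from Lemma \ref{weight}, normalized by $\Psi(\theta_*)=0$. We will show that $\theta_*$ is stable. This contradiction proves the theorem.

\smallskip\noindent\emph{Step 1: the weight.}
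Write $\theta=(x,t)$ in local coordinates. Let $\psi$ be the second-order Taylor polynomial of $\Psi$ at $\theta_*$, minus $2|\theta-\theta_*|^2$. There are a ball $U_0$ centered at $\theta_*$, with closure in $Q$, and $\varepsilon,\delta>0$ such that \eqref{nondeg} holds in $U_0$ whenever $|A-\bar A|\le\varepsilon$, and
\begin{equation}\label{touch}\psi(\theta)\le-|\theta-\theta_*|^2\quad\text{on }\cF\cap U_0.\end{equation}
This fixes the constants $C$ and $\lambda_0$ of section \ref{Tools}. For $\lambda\ge\lambda_0$, let $U\subset U_0$ be a ball centered at $\theta_*$ on which $\lambda|\psi|\le1$. Take $\chi\in C_c^\infty(U)$ with $0\le\chi\le1$ and $\chi=1$ near $\theta_*$. Let $Z$ be the support of $(\nabla\chi,\partial_t\chi)$.

\smallskip\noindent\emph{Step 2: the coupled estimate.}
Put $u:=\chi v$, $w:=\chi W$, and
\[R:=\|e^\varphi f\|_{L^2(U)}+\|e^\varphi v\|_{L^2(Z)}+\nu\|e^\varphi W\|_{L^2(Z)}.\]
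By \eqref{vort}, \eqref{mW}, and \eqref{neg},
\[\|e^\varphi P_\nu w\|_-\le C\|e^\varphi u\|+C'R.\]
The functions $\curl u-w$ and $\dv u$ are supported in $Z$ and bounded by $C'|v|$. Hence \eqref{S2}, \eqref{neg}, and \eqref{S1} give, for large $s$,
\[\lambda^2\|e^\varphi u\|^2\le C\lambda\sigma\|e^\varphi w\|_-^2+C'R^2\le C\|e^\varphi u\|^2+C'R^2.\]
The constant $C$ does not depend on $\lambda$, $U$, or $\chi$. We now fix $\lambda$ with $\lambda^2\ge2C$, together with the corresponding $U$ and $\chi$, and obtain
\begin{equation}\label{key}\|e^\varphi\chi v\|\le C'R,\qquad s\ge s_0,\end{equation}
where $s_0$ is independent of $(\nu,A,B)\in\cC(M,\varepsilon)$.

\smallskip\noindent\emph{Step 3: conclusion.}
Since $\theta_*\notin Z$, \eqref{touch} provides $\eta>0$ such that the compact set $Z_+:=Z\cap\{\psi\ge-\eta\}$ consists of stable points. After decreasing $\varepsilon$, we have \eqref{holder} in a neighborhood of $Z_+$ with some exponent $\alpha$. Put $\cD_1:=\cD^\alpha\cM^{1-\alpha}$, so that $\cD\le\cD_1\le\cM$. Lemma \ref{energy}(i) and $\nu\le1$ give
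\[\|v\|_{L^2(Z_+)}+\nu\|W\|_{L^2(Z_+)}\le C'\cD_1,\qquad\|v\|_{L^2(Z)}+\nu\|W\|_{L^2(Z)}\le C'\cM.\]

Let $G$ be a neighborhood of $\theta_*$ on which $\chi=1$ and $\psi\ge-\eta/2$. We have $\varphi\le3s$ on $U$, $\varphi\le se^{-\lambda\eta}$ on $Z\setminus Z_+$, and $\varphi\ge se^{-\lambda\eta/2}$ on $G$. With $\mu:=e^{-\lambda\eta/2}-e^{-\lambda\eta}>0$, estimate \eqref{key} yields
\[\|v\|_{L^2(G)}\le C'\big(e^{3s}\cD_1+e^{-\mu s}\cM\big),\qquad s\ge s_0.\]
If $\cD_1=0$, let $s\to\infty$. Otherwise take $s=s_0+(3+\mu)^{-1}\log(\cM/\cD_1)$. In both cases we obtain \eqref{holder} on $G$ with exponent $\alpha\mu/(3+\mu)$. Thus $\theta_*$ is stable.\qed

\subsection{Proof of Theorem \ref{sharp}}
We use the short-wave solutions of \cite{FV} and \cite{LH}. Let $(x_0,t_0)\in G$ be hidden, with interval $[t_-,t_+]$. Then $t_-<t_0<t_+$. Choose a small coordinate ball $O$ centered at $x_0$ such that the tube
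\[\{(X_{t_0,t}(x),t)\mid x\in O,\ t_-\le t\le t_+\}\]
avoids $\overline\omega$, and avoids $\overline\Omega$ at each endpoint $t_\pm\notin\{0,T\}$.

Put $D:=\partial_t+A\cdot\nabla$. In the tube, solve $D\Phi=0$ with $\Phi(x,t_0)=x_1$. Then $\xi:=\nabla\Phi$ does not vanish, and $D\xi_i=-\sum_j\xi_j\partial_iA_j$. Next solve the linear equation
\[D\gamma+B\gamma=\pi\xi,\qquad\pi:=|\xi|^{-2}\Big(\xi\cdot B\gamma+\sum_{i,j}\gamma_i\xi_j\partial_iA_j\Big),\]
with $\gamma(x,t_0)=\zeta(x)(0,1,0,\dots,0)$, where $\zeta\in C_c^\infty(O)$ and $\zeta(x_0)=1$. The choice of $\pi$ gives $D(\gamma\cdot\xi)=0$, so $\gamma\cdot\xi=0$. Define
\[v^k_j:=\sum_l\partial_l\Big(\frac{\xi_l\gamma_j-\xi_j\gamma_l}{\mathrm ik|\xi|^2}e^{\mathrm ik\Phi}\Big),\qquad p^k:=\frac{\mathrm i\pi}ke^{\mathrm ik\Phi}.\]
Then $\dv v^k=0$ and $v^k=(\gamma+k^{-1}\gamma')e^{\mathrm ik\Phi}$, where $\gamma'$ is smooth and independent of $k$. For $\nu\le k^{-3}$,
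\[g^k:=P_\nu v^k+Bv^k+\nabla p^k=O(k^{-1}+\nu k^2)=O(k^{-1}).\]

Extend $v^k$, $p^k$, and $g^k$ by zero outside the tube. The jumps at $t_\pm$ do not occur in $Q$, so the equation for $v^k$ holds in $Q$. Let $\tilde v$ solve \eqref{oseen} on $\T^d$ with source $g^k$ and $\tilde v(0)=0$. The energy estimate gives $\|\tilde v\|\le C/k$ uniformly in $\nu$. Hence $v^k-\tilde v$ solves \eqref{oseen} in $Q$ with $f=0$. It is bounded in $L^2(Q)$ and is $O(1/k)$ in $L^2(\omega\times(0,T))$. Its $L^2(G)$ norm tends to $\|\gamma\|_{L^2(G)}>0$. Its real part or its imaginary part is the required solution.\qed

\subsection{Proof of Theorem \ref{global}}
By \eqref{GCC}, $\Gamma=\emptyset$, and we claim that every point of $Q$ is visible. A particle that starts in $\Omega\setminus\omega$ meets $\omega$ by assumption. Any other particle that reaches the compact set $\Omega\setminus\omega$ lies in $\omega$ just before it first does so. This proves the claim, so Theorem \ref{local} applies to every compact subset of $Q$. Put $I:=[T/3,2T/3]$.

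(i) Take $\chi\in C_c^\infty(\Omega)$ equal to $1$ near $\Omega\setminus\omega$, and let $e$ be as in Lemma \ref{energy}(ii). On $\T^d$, the $L^2$ distance of a field to its mean is bounded by the $H^{-1}$ norms of its curl and divergence. The mean is in turn bounded by this distance and the $L^2(\omega)$ norm of the field. Applying this to $\chi v(t)$ gives
\[\|v(t)\|_{L^2(\Omega)}^2\le C\big(e(t)+\|v(t)\|_{L^2(\omega)}^2\big).\]
Lemma \ref{energy}(ii) and Gronwall's inequality, used in both time directions, now yield
\[\cM^2\le C\int_Ie(t)\,dt+C\cD^2\le C\|v\|_{L^2(\supp\chi\times I)}^2+C\cD^2.\]
By Theorem \ref{local}, $\cM\le C\cD^\alpha\cM^{1-\alpha}$, and therefore $\cM\le C\cD$.

(ii) Lemma \ref{energy2} gives $\cM\le C|v(0)|_2$. Hence, by Theorem \ref{local},
\[\|v\|_{L^2(\T^d\times I)}\le C\cD^\alpha|v(0)|_2^{1-\alpha}.\]
By Lemma \ref{energy2} again, the left-hand side is at least $C^{-1}|v(T)|_2$, and also at least $C^{-1}e^{-CN_0}|v(0)|_2$. This proves \eqref{final} and the first estimate in \eqref{initial}; in particular $\cD>0$ there.

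For the second estimate, put $n:=\nu E^2/|v(0)|_2^2$. If $n\le1$, the first estimate gives $|v(0)|_2\le C\cD$. If $n>1$, it gives $\sqrt\nu E/\cD\le C\sqrt n\,e^{Cn}$, so that $\log(2+\sqrt\nu E/\cD)\le Cn$. Since $|v(0)|_2=\sqrt\nu E/\sqrt n$, the proof is complete.\qed

\subsection{Proof of Theorem \ref{nonlinear}}
The difference $v:=u_1-u_2$ solves \eqref{oseen} with $A=u_1$, $Bv=v\cdot\nabla u_2$, and $f=0$. Moreover, $\cM$ is bounded in terms of $M$ and $Q$. The claims follow from Theorem \ref{local} and Theorem \ref{global}(i).\qed

\subsection{Proof of Theorem \ref{control}}
Consider the adjoint system
\[-\partial_t\phi-A\cdot\nabla\phi-\nu\Delta\phi+B^{\mathsf T}\phi+\nabla q=0,\qquad\dv\phi=0.\]
After time reversal it has the form \eqref{oseen}. The particle paths are unchanged, so \eqref{GCC} still holds. With $\beta:=(1-\alpha)/\alpha$, estimate \eqref{final} and Young's inequality give
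\[|\phi(0)|_2\le C\eta^{-\beta}\|\phi\|_{L^2(\omega\times(0,T))}+\eta|\phi(T)|_2.\]
By the Hahn--Banach theorem, there are $f\in L^2(\omega\times(0,T))$ and a divergence-free field $v_1$, with $\|f\|\le C\eta^{-\beta}|v_0|_2$ and $|v_1|_2\le\eta|v_0|_2$, such that
\[\int_{\T^d}v_0\cdot\phi(0)+\int_0^T\!\!\int_\omega f\cdot\phi=\int_{\T^d}v_1\cdot\phi(T)\]
for all adjoint solutions. This identity means that $v(T)=v_1$.

For $\nu=0$, Theorem \ref{global}(i) and Lemma \ref{energy2} give $|\phi(0)|_2\le C\|\phi\|_{L^2(\omega\times(0,T))}$. The same argument then applies with $v_1=0$.\qed

\section{Appendix}
\subsection{Proof of Lemma \ref{energy}}
In case (i), take $\chi\in C_c^\infty(G)$ equal to $1$ on $K$. In both cases, put
\[w:=\chi W,\qquad g:=(1-\Delta)^{-1}w,\qquad e(t):=\|g(t)\|_{H^1}^2=\|w(t)\|_{H^{-1}}^2,\]
where the Sobolev norms on $\T^d$ are defined through $1-\Delta$. Let $n(t)$ be the $L^2$ norm of $(v(t),f(t))$ on the slice of $\supp\chi$ at time $t$. As in \eqref{mW}, we have $\|w\|_{H^{-1}}+\|W\nabla\chi\|_{H^{-1}}\le Cn$.

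Let $b$ be the product of $A$ with a cutoff function that equals $1$ near $\supp\chi$. Then $b$ and $\dv b$ are Lipschitz on $\T^d$. By \eqref{vort} and \eqref{comm},
\[\partial_tg+b\cdot\nabla g-\nu\Delta g=h_1+\nu h_2,\qquad\|h_1\|_{H^1}+|h_2|_2\le Cn,\]
where $h_2:=-2(1-\Delta)^{-1}\dv(W\nabla\chi)$. We take the $H^1$ inner product with $g$. The transport term contributes $O(e)$ after integration by parts, and $\|g\|_{H^2}=|w|_2$. Hence
\[\big|\tfrac12e'+\nu|w|_2^2\big|\le Cn^2+C\nu n|w|_2\le Cn^2+\tfrac\nu2|w|_2^2.\]
For $\nu>0$ this calculation is legitimate because $g\in L^2(0,T;H^2)$ and $\partial_tg\in L^2(0,T;L^2)$. For $\nu=0$ it follows from Friedrichs' lemma, applied to the transport equations for $g$ and $\nabla g$. This proves (ii), and integration over $(0,T)$ proves (i).\qed

\subsection{Proof of Lemma \ref{energy2}}
The energy identity
\[\tfrac12\tfrac d{dt}|v|_2^2+\nu|\nabla v|_2^2=-\int_{\T^d}Bv\cdot v\]
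proves the first claim and the case $\nu=0$.

For $\nu>0$ we use the Dirichlet quotient $N:=\nu|\nabla v|_2^2/|v|_2^2$, as in \cite{BT}. Since $v(0)\in H^1$, we have $v\in L^2(0,T;H^2)\cap H^1(0,T;L^2)$. As long as $v(t)\ne0$,
\[\tfrac12N'|v|_2^2=-|\nu\Delta v+Nv|_2^2+\int_{\T^d}Bv\cdot(\nu\Delta v+Nv)+\nu\int_{\T^d}(A\cdot\nabla v)\cdot\Delta v.\]
After an integration by parts, the last term is bounded by $C\nu|\nabla v|_2^2$. Hence $N'\le C(1+N)$, and so $N\le C(1+N_0)$. The energy identity then gives
\[\tfrac d{dt}\log|v|_2\ge-C(1+N_0).\]
Thus $v(t)$ never vanishes, and the stated bound follows.\qed

\end{document}
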